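\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\g}{\mathbf{g}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\Db}{\underline{D}}
\newcommand{\Cb}{\underline{C}}
\newcommand{\Bb}{\underline{B}}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\etab}{\underline{\eta}}
\newcommand{\omb}{\underline{\omega}}
\newcommand{\dk}{\mathfrak{d}}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\kk}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\nab}{\nabla}
\newcommand{\pr}{\partial}
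\newcommand{\les}{\lesssim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sdiv}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rk}[thm]{Remark}
\newtheorem{df}[thm]{Definition}
\title{Null infinity and exterior stability\\ for large data with borderline decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Klainerman and Nicol\`o proved in 2003 that Minkowski spacetime is stable outside an outgoing null cone. In 2024, Shen reached the borderline decay rate for small data. In this paper, we treat borderline decay of arbitrary size. We prove that a complete outgoing null hypersurface with large borderline data has a uniform future neighborhood foliated by complete null hypersurfaces, provided its generators separate at least like $s^p$ with $p>\frac12$, where $s$ is the affine parameter. The exponent $\frac12$ is sharp: we construct a complete, expanding light cone with rate $s^{\frac12-o(1)}$ on which trapped spheres accumulate. The same estimates give the exterior stability, under non-decaying perturbations, of all smooth self-similar vacuum spacetimes of Fefferman--Graham type, however far from Minkowski.

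\medskip
\noindent\textbf{Keywords:} exterior stability, double null foliation, borderline decay, large data, null infinity.
\end{abstract}

\section{Introduction}
\subsection{Einstein vacuum equations and the initial value problems}
We study Lorentzian $4$--manifolds $(\mathcal M,\g)$ satisfying
\begin{equation}\label{EVE}
\mathbf{Ric}(\g)=0.
\end{equation}
Initial data may be posed in two ways. Cauchy data consist of a Riemannian $3$--manifold $(\Si,g)$ and a second fundamental form $k$ subject to the constraint equations, and they have a unique maximal development \cite{CBG}. Characteristic data consist of the degenerate metrics of two transversal null hypersurfaces $C_0$ and $\Cb_0$, each subject to the Raychaudhuri equation, together with the torsion of $C_0\cap\Cb_0$. They have a development near $C_0\cup\Cb_0$ \cite{Ren,Luk}. All data in this paper are smooth.

If $C_0$ is future complete, the neighborhood given by the local theory may become thinner and thinner along $C_0$. The question of this paper is when it does not, that is, when the solution contains a piece of future null infinity.

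\subsection{Previous works}
Christodoulou and Klainerman \cite{CK} established the global stability of Minkowski spacetime. Klainerman and Nicol\`o \cite{KN} treated the exterior of an outgoing cone by means of a double null foliation, and Lindblad and Rodnianski \cite{LR} gave a proof in wave coordinates. The decay required of $g-e$, where $e$ is the Euclidean metric, was lowered to $r^{-1/2}$ by Bieri \cite{Bieri} and to any negative power of $r$ by Shen \cite{Shen23}; see also \cite{LOW}.

The \emph{borderline} case is the scale invariant one, $g-e=O(\ep)$ and $k=O(\ep/r)$. There, Shen proved exterior stability in \cite{Shen24}, and global stability under an additional weighted $L^2$ condition in \cite{Shen26}. Borderline data are constructed in \cite{SW,ChK}. In all these stability theorems the data are close to Minkowski, or become so far out.

For large data, the closest results are those of Li and Zhu \cite{LZ1,LZ2}. They construct a piece of null infinity near a complete outgoing cone, assuming decay which forces the Hawking mass to have a finite limit. See \cite{Ang} for related constructions with curvature singularities. Thus, in these works too, the scale invariant size of the data tends to zero at infinity. Rodnianski and Shlapentokh-Rothman \cite{RSR} construct large self-similar and asymptotically self-similar solutions near a cone whose data are exactly self-similar and shear free.

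Our goal is to allow a shear which is large at every scale.

\subsection{Borderline decay on a null hypersurface}
Let $S$ be a closed oriented surface and $C_0\simeq[1,\infty)\times S$ a future complete null hypersurface, whose first coordinate $s$ is affine along the generators. We denote by $\ga(s)$ the metrics of the sections, by $\nab$ their connection, and we put $\chi':=\frac12\pr_s\ga$. The Raychaudhuri equation $\pr_s\tr\chi'=-|\chi'|^2$ and the absence of focal points imply
\[
\int_s^\infty|\chi'|^2\,ds'=\tr\chi'(s)\le\frac{2}{s-1}.
\]
So completeness already forces $|\chi'|\les s^{-1}$ on average, and there is no slower rate to consider. We assume this rate pointwise, with an arbitrary constant.

\begin{df}\label{dfborder}
Let $\ell(s)>0$ be smooth with $|s\ell'|\le\ell$. We say that $C_0$ has \emph{borderline decay at scale $\ell$} if there are constants $c>0$ and $A_0,A_1,\dots$ such that
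\begin{align}
\ell(s_2)^{-2}\ga(s_2)&\ge c\,\ell(s_1)^{-2}\ga(s_1),&&1\le s_1\le s_2,\label{growth}\\
|(\ell\nab)^i\chi'|&\le A_i\,s^{-1},&&i\ge0.\label{border}
\end{align}
\end{df}

Condition \eqref{growth} says that neighboring generators separate at least as fast as $\ell$, in every direction. Condition \eqref{border} says that $\chi'$ is regular at the length $\ell$. On a Minkowski cone one can take $\ell=s$.

\subsection{Main results}
\begin{thm}[Existence up to null infinity]\label{thmA}
Consider characteristic data on $C_0\cup\Cb_0$, where $\Cb_0$ issues from the section $s=1$ and carries arbitrary data. Assume that $C_0$ has borderline decay at scale $\ell$ and that
\[
\ell(s)\ge c\,s^p\qquad\text{for some }p>\tfrac12.
\]
Let $u$ be an affine parameter on $\Cb_0$, vanishing on $C_0$. Then there exists $u_*>0$ such that \eqref{EVE} has a smooth solution with a double null foliation $(u,s)$ on $[0,u_*]\times[1,\infty)\times S$, with the following properties:
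\begin{itemize}
\item Every outgoing leaf $C_u$ is future complete, has affine parameter comparable to $s$, and has positive expansion.
\item Identifying sections along the incoming generators, $\ga(u,s)=(1+O(s^{-\ka}))\ga(0,s)$ for some $\ka>0$.
\end{itemize}
The constant $u_*$ depends only on $p$, $c$, $\ell(1)$, finitely many $A_i$ and the data on $\Cb_0$.
\end{thm}

No smallness is assumed. We do not assume either that the sections converge after rescaling, that they grow at the same rate in all directions, or that the Bondi mass is finite. Examples far from any Minkowski cone are given in Remark \ref{examples}.

\begin{thm}[Sharpness of the exponent]\label{thmB}
There exist characteristic data with $S=\mathbb S^2$, Minkowskian on $\Cb_0$, such that:
\begin{itemize}
\item $C_0$ is future complete, has positive expansion, and has borderline decay at a scale $\ell$ with $\ell(s)\ge c_p\,s^p$ for every $p<\frac12$.
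\item For sequences $u_j\to0$ and $s_j\to\infty$, the solution exists on $[0,u_j]\times[1,s_j]\times\mathbb S^2$, and the sphere $\{u=u_j,\,s=s_j\}$ is trapped.
\end{itemize}
In particular, no $C_{u_j}$ extends to a smooth future complete null hypersurface.
\end{thm}

The hypotheses of Theorem \ref{thmA} follow from a curvature bound with an explicit constant. Let $\alpha_{AB}:=\mathbf R(e_A,\pr_s,e_B,\pr_s)$.

\begin{cor}\label{corK}
Assume that $\chi'>\frac12\ga$ at $s=1$ and that, for some $c_1<\frac14$ and $p_0>\frac12$,
\[
s^2\alpha\le c_1\ga,\qquad\qquad \sup_{C_0}\,s^2|(s^{p_0}\nab)^i\alpha|<\infty\quad\text{for all }i\ge0.
\]
Then the conclusion of Theorem \ref{thmA} holds.
\end{cor}

The number $\frac14$ is Kneser's constant: if $s^2\alpha=\operatorname{diag}(c_1,-c_1)$ in a parallel frame with $c_1>\frac14$, then $C_0$ itself has focal points.

We turn to Cauchy data. A \emph{smooth self-similar exterior} is a vacuum metric
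\begin{equation}\label{selfsim}
\g_0=-4\Om_0^2\,dU\,dV+V^2(\ga_0)_{AB}\Big(d\theta^A-xb^A\frac{dV}{V}\Big)\Big(d\theta^B-xb^B\frac{dV}V\Big),\qquad x:=-\frac UV,
\end{equation}
on $\{V>0,\ 0\le x\le x_0\}$, where $\Om_0>0$, $\ga_0$ and $b$ are smooth functions of $(x,\theta)\in[0,x_0]\times S$. The Minkowski region $0\le t\le r$ is an example. Others are the time reverses of the Fefferman--Graham type solutions of \cite{RSR}, for which $\ga_0|_{x=0}$ is any metric on any $S$. Let $(g_0,k_0)$ be the data induced on the spacelike hypersurface $\Si_0:=\{x=x_0,\ V\ge1\}$, and $D_0$ the connection of $g_0$.

\begin{thm}[Exterior stability]\label{thmC}
For every smooth self-similar exterior there exist $N\in\mathbb N$ and $\ep_1,x_1,V_1>0$ with the following property. Let $(g,k)$ be vacuum data on $\Si_0$ with
\[
\sum_{i\le N}\Big(V^i|D_0^i(g-g_0)|+V^{i+1}|D_0^i(k-k_0)|\Big)\le\ep_1.
\]
Then the development of $(g,k)$ contains a spacelike hypersurface $\Si$ whose data are close, in the same scale invariant sense, to those of $\{x=x_1,\ V\ge V_1\}$. The future domain of dependence of $\Si$ has a double null foliation whose outgoing leaves are all complete, and which obeys the estimates of Theorem \ref{main}.
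\end{thm}

\begin{rk}
For Minkowski spacetime, Theorem \ref{thmC} gives back the existence and completeness statement of \cite{Shen24}, with many more derivatives and weaker rates. Its novelty is that the background may be large. Our results say nothing on the region $u>u_*$, and the endpoint $p=\frac12$ is left open.
\end{rk}

\subsection{Main ideas}
The exponent $\frac12$ has a simple origin. Curvature of size $\ell^{-2}$ on the sections produces an incoming expansion of size $s/\ell^2$. A strip of fixed width in $u$ is therefore asymptotically thin when $\ell\gg\sqrt s$. The same exponent separates the two homothetic cones of the self-similar Vaidya spacetimes \cite{HWE}, the inner of which is an event horizon.

The difficulty is that a large shear of size $s^{-1}$ changes the exponents in every transport and energy estimate, so the weights of \cite{KN,Shen24} are no longer adapted. We let the top order energy grow polynomially, and prove that its exponent does not depend on the number of derivatives. Interpolation then makes the loss at low order as small as we wish, and the thinness of the strip absorbs it. This scheme comes from the work of Rodnianski--Speck \cite{RS} and Fournodavlos--Rodnianski--Speck \cite{FRS} on Big Bang singularities. The unknowns of the energy estimate are essentially the renormalized quantities of Luk--Rodnianski \cite{LuRo}, so that $\alpha$ and $\underline\alpha$ never appear.

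To make the exponent uniform, we measure the differentiated indices with an auxiliary metric $h$, which is constant along incoming generators and expands along outgoing ones. The large terms created by commutation then have a good sign.

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{sec2} contains the geometric set-up and the equations.
\item Section \ref{sec3} states a general theorem covering both types of data, and reduces it to two intermediate results.
\item Section \ref{sec4} draws the first consequences of the bootstrap assumptions.
\item Sections \ref{sec5} and \ref{sec6} prove the hyperbolic and the transport estimates.
\item Section \ref{sec7} deduces Theorems \ref{thmA} and \ref{thmC} and Corollary \ref{corK}.
\item Section \ref{sec8} proves Theorem \ref{thmB}.
\end{itemize}

\section{Preliminaries}\label{sec2}
\subsection{Geometric set-up}
Let $u,v$ be optical functions increasing to the future, with level sets $C_u$, $\Cb_v$ and sections $S_{u,v}=C_u\cap\Cb_v\simeq S$. Let $L,\Lb$ be the null normals of $S_{u,v}$ with $Lv=\Lb u=1$ and $Lu=\Lb v=0$, and define $\Om>0$ by $\g(L,\Lb)=-2\Om^2$.

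We write $\ga$, $\nab$, $K$ for the metric, connection and Gauss curvature of $S_{u,v}$. On tensors tangent to the sections, $D,\Db$ are the projected Lie derivatives and $\nab_4,\nab_3$ the projected covariant derivatives along $L,\Lb$. With $\mathbf D$ the spacetime connection, the Ricci coefficients are defined by
\[
\chi=\tfrac12D\ga,\quad\chib=\tfrac12\Db\ga,\quad\om=L\log\Om,\quad\omb=\Lb\log\Om,\quad\mathbf D_{\Lb}L=2\Om^2\eta^\sharp,\quad\mathbf D_L\Lb=2\Om^2\etab^\sharp.
\]
These are the conventions of \cite[Chapter 1]{Chr}, except that our $\chi,\chib$ are $\Om$ times those used there. We have
\begin{equation}\label{ident}
\mathbf D_LL=2\om L,\qquad\eta+\etab=2\nab\log\Om,\qquad[\Lb,L]=2\Om^2(\eta-\etab)^\sharp.
\end{equation}
A hat denotes the traceless part. The symbol $*$ denotes a linear combination of contractions by $\ga$ and its area form $\in$, and ${}^*\xi_A=\in_{AC}\xi^C$. The \emph{conjugate} of a quantity or an equation is obtained by exchanging $L$ and $\Lb$, and is underlined.

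\subsection{Null structure equations}
We set $B:=\sdiv\chi-\nab\tr\chi$.

\begin{prop}\label{nulles}
In vacuum, the following equations and their conjugates hold:
\begin{align}
\nab_4\chib+\tfrac12\tr\chi\,\chib+\tfrac12\tr\chib\,\chi&=\Om^2\big(\nab\etab+(\nab\etab)^t+2\etab\otimes\etab-K\ga\big),\label{echib}\\
D\eta&=B+\tr\chi\,\etab,\label{eeta}\\
L\omb&=\Om^2\big(K+2\eta\cdot\etab-|\eta|^2\big)+\tfrac12\big(\tr\chi\tr\chib-\chi\cdot\chib\big),\label{eomb}\\
L\tr\chi&=2\om\tr\chi-|\chi|^2,\label{ray}\\
LK&=\sdiv B-\tr\chi\,K.\label{eK}
\end{align}
\end{prop}
\begin{proof}
The first four are the structure equations of \cite[Chapter 1]{Chr}, with $\rho$ and $\beta$ eliminated by the Gauss and Codazzi equations. The last is the variation of the Gauss curvature under $D\ga=2\chi$.
\end{proof}

\subsection{Renormalized equations}
We define
\[
\sigma:=\curl\eta=-\curl\etab,\qquad\mu:=K-\sdiv\eta,\qquad\Theta:=\nab\tr\chi-(\eta+\etab)\tr\chi.
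\]
\begin{prop}\label{renorm}
The following equations and their conjugates hold:
\begin{align*}
\nab_3B&=\Om^2(\nab K-{}^*\nab\sigma)+\Om^2(\eta,\etab)*(K,\nab\eta,\eta*\eta)+\chi*\nab\chib+\chib*\nab\chi,\\
L\sigma&=\curl B-\tr\chi\,\sigma+\curl(\tr\chi\,\etab),\\
L\mu&=\chi*(K,\nab\eta,\nab\etab)+\nab\chi*(\eta,\etab),\\
D\Theta&=2\om\Theta-\nab|\chi|^2+(\eta+\etab)|\chi|^2.
\end{align*}
\end{prop}
\begin{proof}
Apply $\sdiv-\nab\tr$ to the conjugate of \eqref{echib}, and use
\[
\nab^C(\nab_C\eta_A+\nab_A\eta_C)-2\nab_A\sdiv\eta=-{}^*\nab_A\sigma+2K\eta_A.
\]
This gives the first equation. The second is the curl of \eqref{eeta}. The third is \eqref{eK} minus the divergence of \eqref{eeta}. For the fourth, note that $\Theta=\Om^2\nab(\Om^{-2}\tr\chi)$ and that \eqref{ray} reads $L(\Om^{-2}\tr\chi)=-\Om^{-2}|\chi|^2$.
\end{proof}

\section{Main theorem}\label{sec3}
\subsection{Domains and weights}
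We treat two cases at once, labeled by $\iota\in\{0,1\}$.
\begin{itemize}
\item \emph{Characteristic data} ($\iota=0$). The domain is $\{0\le u\le1,\ v\ge0\}$. We put $\Si_3:=C_0$ and $\Si_4:=\Cb_0$.
\item \emph{Cauchy data} ($\iota=1$). The domain is $\{u\le0,\ u+v\ge0\}$. We put $\Si_3=\Si_4:=\{u+v=0\}$.
\end{itemize}
Let $\tau:=v+\iota u$. The integral curves of $\Lb$ start on $\Si_3$, and those of $L$ start on $\Si_4=\{\tau=0\}$. The vectorfield $L-\iota\Lb$ is tangent to $\Si_3$.

The data and the initial values of $u,v$ determine all Ricci coefficients on $\Si_3\cup\Si_4$. For $\iota=0$, one integrates the equations of Proposition \ref{nulles}. For $\iota=1$, let $a=|dv|_g^{-1}$, let $\mathbf n=a\,dv^\sharp$, and let $\vartheta$ be the second fundamental form of the sections in $\Si_3$. With $k=\g(\mathbf D_\cdot T,\cdot)$ and $T$ the future unit normal,
\begin{equation}\label{cauchy}
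\Om=\tfrac a2,\qquad\chi,\chib=\tfrac a2(k|_S\pm\vartheta),\qquad2\om,2\omb=a\,k(\mathbf n,\mathbf n)\pm\mathbf n(a),\qquad\eta,\etab=\nab\log a\mp k(\mathbf n,\cdot).
\end{equation}

We fix constants $A\ge2$ and $0<\ka\le\frac12$, a number $q\in[\ka,A]$, and a reference metric $\ga_*$ on $S$.

\begin{df}
A smooth positive function $\la=\la_1(u)\la_2(v)$ is an \emph{admissible weight} if
\begin{equation}\label{weight}
-A\le\pr_u\log\la\le0,\qquad-A\le\pr_v\log\la\le q,\qquad W:=e^{(q+\ka)\tau}\frac{\la(u,-\iota u)^2}{\la(u,v)^2}\le Ae^{-\ka\tau}.
\end{equation}
\end{df}
Note that $W=1$ on $\Si_4$. The integrals of $e^{-\ka\tau/2}$, and hence of $W$, along the curves of $L$ and $\Lb$ are uniformly bounded.

\subsection{Fundamental norms}
We write $\dk:=\la\nab$, $\nu:=\Om/\la$ and $|\dk^{\le j}\phi|:=\sum_{i\le j}|\dk^i\phi|$. We group the unknowns by the direction in which they are transported:
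\[
X_3:=(\chi,\ \om,\ \la\etab,\ \la^2K),\qquad\qquad X_4:=(\chib,\ \omb,\ \la\eta,\ \nu).
\]
For $j\ge1$, we define the pointwise quantity
\begin{align*}
\mo_j:={}&|\dk^{\le j}\dk(\chi,\om)|+|\dk^{\le j+1}(\la\etab,\la^2K)|+|\dk^{\le j-1}\dk\omb|+|\dk^{\le j}(\la\eta)|\\
&+W^{-\frac12}\big(\nu^2+|\dk^{\le j}\chib|\big)^{\frac12}.
\end{align*}
It does not contain the undifferentiated $\chi$, $\om$, $\omb$, which are allowed to be large.

\subsection{Statement of the main theorem}
\begin{thm}[Main theorem]\label{main}
There exist $m=m(A,\ka)$ and $\ep_*=\ep_*(A,\ka,\ga_*)>0$ such that the following holds for $0<\ep_0\le\ep_*$. Let $\la$ be admissible, and assume that the data satisfy:
\begin{itemize}
\item[(D1)] $|\chi|,|\om|,|\omb|\le A$ and $\mo_{2m}\le\ep_0$ on $\Si_3\cup\Si_4$, and $\ga_*\le\la^{-2}\ga\le\ep_0^{-4}\ga_*$ on $\Si_4$.
\item[(D2)] $\ka\le2\om\le q$ on $\Si_3$.
\item[(D3)] The sections of $\Si_3$ carry a smooth family of metrics $h$ with
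\[
A^{-1}\ga\le h\le A\ga,\qquad|\dk h|\le\ep_0,\qquad(D-\iota\Db)h\ge2(\pr_v\log\la+2\ka)h.
\]
\end{itemize}
Then \eqref{EVE} has a smooth solution in double null gauge on the whole domain. It satisfies
\begin{equation}\label{final}
\mo_m\les\ep_0,\qquad|\chi|,|\omb|\le2A,\qquad\ka/2\le2\om\le q+\ka.
\end{equation}
Every $C_u$ is future complete and has $\tr\chi>0$. If the data are only given for $v\le v_*$, existence and \eqref{final} hold for $v\le v_*$.
\end{thm}

It is essential to distinguish two kinds of constants in Sections \ref{sec3}--\ref{sec6}:
\begin{itemize}
\item $C_0$, when used as a constant, depends only on $A$ and $\ka$. It may change from line to line, but it is \emph{independent of $m$}.
\item The constants in $\les$ and $O(\cdot)$ may also depend on $m$ and $\ga_*$.
\end{itemize}
We put $\ep:=\ep_0^{2/3}$ and $R:=\ep_0^{-1}e^\tau$. We choose $\ep_*$ last, so that $\ep$ absorbs the constants of the second kind.

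\subsection{Main intermediate results}
Let $\kk$ be the part of the domain where $u\le u_1$, $v\le v_1$ and $u+v<t$. The \emph{bootstrap assumptions} are that a smooth solution exists on $\kk$ and satisfies
\begin{equation}\label{boot}
\mo_m\le\ep,\qquad|\chi|,|\omb|\le2A,\qquad\ka/2\le2\om\le q+\ka.
\end{equation}

\begin{thm}\label{M1}
There exists $C_*=C_*(A,\ka)$ such that, for any $m\ge8$, (D1)--(D3) and \eqref{boot} imply
\begin{equation}\label{high}
|\dk^{\le2m-5}(X_3,X_4)|\les R^{C_*}\qquad\text{in }\kk.
\end{equation}
Moreover, the solution extends smoothly to the closure of $\kk$.
\end{thm}

\begin{thm}\label{M2}
Assume in addition that $3(C_*+2)\le\frac\ka2(m-5)$. Then, in $\kk$,
\[
\mo_m\les\ep_0,\qquad|\chi|,|\omb|\le A+O(\ep_0),\qquad\ka-O(\ep_0)\le2\om\le q+O(\ep_0).
\]
\end{thm}

\subsection{Proof of the main theorem}
Fix $m$ as in Theorem \ref{M2}, and a point $(u_1,v_1)$ of the domain. By local existence \cite{CBG,Ren}, the assumptions \eqref{boot} hold for small $t>0$. Suppose that they hold for some $t\le u_1+v_1$. By Theorems \ref{M1} and \ref{M2}, the solution is smooth up to the spacelike slice $u+v=t$, and \eqref{boot} holds there with strict inequalities.

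If $t<u_1+v_1$, we continue the solution by solving the Cauchy problem from this slice. When $\iota=0$, we also use Rendall's theorem \cite{Ren} at the spheres where the slice meets $C_0$ and $\Cb_0$. The double null foliation and \eqref{boot} persist for a short time. This is the usual last slice argument, see \cite[Chapter 16]{Chr} and \cite{Luk}. Hence we reach $t=u_1+v_1$. Since $(u_1,v_1)$ is arbitrary, the solution exists on the whole domain and satisfies \eqref{final}.

By \eqref{ident}, $\int\Om^2dv$ is an affine parameter on the generators of $C_u$. It is unbounded since $\om>0$. By \eqref{weight} and Lemma \ref{hlemma} below, the area element tends to infinity along each generator. As $\Om^{-2}\tr\chi$ is nonincreasing by \eqref{ray}, it must be positive everywhere. \qed

\section{First consequences of the bootstrap assumptions}\label{sec4}
Throughout Sections \ref{sec4}--\ref{sec6} we assume (D1)--(D3) and \eqref{boot}. Since $\dk\nu=\frac12\nu(\la\eta+\la\etab)$, we have
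\begin{equation}\label{nu}
|\dk^{\le m+1}\nu|\les\nu\le\ep W^{\frac12}.
\end{equation}

\subsection{The auxiliary metric}
We extend $h$ from $\Si_3$ to $\kk$ by $\Db h=0$.

\begin{lem}\label{hlemma}
In $\kk$, we have
\begin{equation}\label{hest}
(2A)^{-1}\ga\le h\le2A\ga,\qquad|\dk h|\les\ep,\qquad D(\la^{-2}h)\ge2\ka\,\la^{-2}h.
\end{equation}
\end{lem}
\begin{proof}
The first bound follows from $|\Db\ga|\le2\ep^2W$. The second follows from $\Db\nab h=\nab\chib*h$, since $\la$ is nonincreasing in $u$.

For the third, let $H:=Dh-2(\pr_v\log\la+2\ka)h$. Then $H\ge0$ on $\Si_3$ by (D3). Since $\pr_v\log\la$ is independent of $u$, we have $\Db H=\mathcal L_\xi h$ with $\xi=[\Lb,L]$. By \eqref{ident},
\[
|\mathcal L_\xi h|\les|\xi||\nab h|+|\nab\xi|\les\nu^2\le\ep^2W.
\]
Hence $H\ge-2\ka h$ in $\kk$.
\end{proof}

\subsection{Commutation}
Let $\phi$ be a covariant tensor. We call \emph{new} the $i$ slots of $\nab^i\phi$ created by the derivatives, and \emph{old} those of $\phi$. We denote by $\langle\cdot,\cdot\rangle_h$ and $|\cdot|_h$ the inner product and the norm which use $h$ on the new slots and $\ga$ on the old ones.

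Let $\DD_4$ act as $D$ on the new slots and as $\nab_4$ on the old ones. That is, $\DD_4\Phi$ is $D\Phi$ minus the contraction of $\chi$ with each old slot of $\Phi$. We define $\DD_3$ by conjugation. By \eqref{hest}, $\Db h=0$ and $\pr_u\la\le0$,
\begin{equation}\label{sign}
\begin{split}
L|\dk^i\phi|_h^2&\le2\langle\dk^i\phi,\la^i\DD_4\nab^i\phi\rangle_h-2i\ka|\dk^i\phi|_h^2,\\
\Lb|\dk^i\phi|_h^2&\le2\langle\dk^i\phi,\la^i\DD_3\nab^i\phi\rangle_h.
\end{split}
\end{equation}
The variation of the Christoffel symbols along $L$ is $\nab_A\chi_{CE}+\nab_C\chi_{AE}-\nab_E\chi_{AC}$. Thus $[\DD_4,\nab]\Phi=\nab\chi*\Phi$, with no undifferentiated $\chi$. Iterating this and the Ricci identity,
\begin{equation}\label{comm}
\DD_4\nab^i\phi-\nab^i\nab_4\phi=\sum_{j=0}^{i-1}\nab^{i-1-j}(\nab\chi*\nab^j\phi),\qquad[\nab^i,\nab]\phi=\sum_{j=0}^{i-1}\nab^{i-1-j}(K*\nab^j\phi),
\end{equation}
and similarly for $\DD_3$. In both sums, the contraction in the term $j=0$ depends only on the rank of $\phi$, and not on $i$. It is the only term in which $\phi$ can appear undifferentiated.

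\subsection{Product and elliptic estimates}
Let $n:=2m-2$. For $j\le n$, we define on each section
\[
(\phi,\psi)_j:=\sum_{i\le j}\int_{S_{u,v}}\langle\dk^i\phi,\dk^i\psi\rangle_h\,\la^{-2}d\ga,\qquad\|\phi\|_j^2:=(\phi,\phi)_j.
\]
We call a tensor $\phi$ \emph{tame} if its rank and $|\phi|$ are at most $C_0$, and $|\dk^i\phi|\les\ep$ for $1\le i\le m-1$. By \eqref{boot} and \eqref{nu}, the entries of $X_3$, $X_4$, $\dk X_3$ and $\dk X_4$ are tame.

A \emph{polynomial} in a list of tensors is a sum of at most $C_0$ contractions of products of entries of the list. Each product has between $1$ and $C_0$ factors, and its coefficient is a function of $(u,v)$ bounded by $C_0$. Polynomials in tame tensors are tame.

\begin{lem}\label{product}
Let $j\le n$, let $\phi$ be tame, and let $\PP$ be a polynomial in a list $\Psi$ of tame tensors. Then
\begin{align}
\|\PP\|_j&\le C_0\|\Psi\|_j,\label{prod}\\
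\pr_v\|\phi\|_j^2&\le2(\phi,\nab_4\phi)_j+C_0\big(\|\phi\|_j^2+\|\chi\|_j^2\big),\label{dv}\\
\pr_u\|\phi\|_j^2&\le2(\phi,\nab_3\phi)_j+C_0\big(\|\phi\|_j^2+\|\chib\|_j^2\big),\label{du}\\
\sum_{i\le n}\int_{S_{u,v}}\big|[\dk^i,\dk]\phi\big|_h^2\,\la^{-2}d\ga&\le C_0\big(\|\phi\|_n^2+\|\la^2K\|_{n-1}^2\big).\label{ricci}
\end{align}
\end{lem}
\begin{proof}
Expand $\dk^i\PP$. There are at most $C_0$ terms in which all derivatives fall on one factor. Each is bounded by $C_0|\dk^i\Psi|_h$, because the contractions involve only old slots.

In every other term at least two factors are differentiated. Since $i\le2m-2$, all of them but at most one carry at most $m-1$ derivatives, and are $O(\ep)$ pointwise. These terms contribute $O(\ep)\|\Psi\|_j$, which proves \eqref{prod}.

The same argument applies to the two sums in \eqref{comm}. The only terms without a factor $O(\ep)$ are $\dk^i\chi*\phi$ and $\dk^{i-1}(\la^2K)*\phi$. They come from $j=0$, so their coefficients do not depend on $i$. In them at most one new slot takes part in $*$, and comparing $h$ with $\ga$ on that slot costs a factor $C_0$. This gives \eqref{ricci}. It also gives \eqref{dv} and \eqref{du}, by \eqref{sign} and the fact that the logarithmic derivatives of $\la^{-2}d\ga$ along $L$ and $\Lb$ are bounded by $C_0$.
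\end{proof}

\begin{lem}\label{hodge}
Let $\xi$ be a tame $1$--form or a tame symmetric traceless $2$--tensor. Then
\[
\|\dk\xi\|_n\le C_0\big(\|\la\sdiv\xi\|_n+\|\la\curl\xi\|_n+\|\xi\|_n+\|\la^2K\|_{n-1}\big).
\]
In the second case the curl may be omitted.
\end{lem}
\begin{proof}
View $\Xi=\dk^i\xi$ as a $1$--form in one old slot, with values in the tensors formed by the remaining slots. Pointwise,
\[
|\nab\Xi|_h^2=|\sdiv\Xi|_h^2+|\curl\Xi|_h^2+\big(\langle\nab_A\Xi_C,\nab^C\Xi^A\rangle_h-|\sdiv\Xi|_h^2\big),
\]
where the displayed derivative is measured with $\ga$. We integrate the bracket by parts twice. What remains is $O\big(\int|K||\Xi|^2+|\nab h||\Xi||\nab\Xi|\big)$, which is absorbed since $\la^2K$ and $\dk h$ are $O(\ep)$. We then reorder the derivatives with \eqref{ricci} and sum over $i\le n$. For a symmetric traceless tensor, the curl is the dual of the divergence up to sign.
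\end{proof}

\section{Hyperbolic estimates (proof of Theorem \ref{M1})}\label{sec5}
\subsection{The system}
Put $P:=\la\Om K$ and $Q:=\la\Om\sigma$, and introduce the lists
\begin{align*}
Y&:=(\chi,\ \om,\ \la\etab,\ X_4),&Z&:=(\dk\chi,\ \dk\chib,\ \la\Om\nab\eta,\ \la\Om\nab\etab,\ P),\\
U_3&:=(\chi,\ \om,\ \la\etab,\ \la\underline\Theta,\ \la\Om\underline\mu,\ \la B,\ P,\ Q),&U_4&:=(X_4,\ \la\Theta,\ \la\Om\mu,\ \la\Bb,\ P,\ Q).
\end{align*}
All their entries are tame. We denote by $\PP$ any polynomial in $(Y,Z)$. We multiply the equations of Propositions \ref{nulles} and \ref{renorm} by the weights, and use \eqref{ident}, \eqref{weight} and $L\nu=(\om-\pr_v\log\la)\nu$. This yields the Bianchi pair
\begin{equation}\label{pair}
\begin{gathered}
\nab_3(\la B)=\nu(\dk P-{}^*\dk Q)+\PP,\\
LP=\nu\la\sdiv(\la B)+\PP,\qquad LQ=\nu\la\curl(\la B)+\PP,
\end{gathered}
\end{equation}
and its conjugate, in which $Q$ becomes $-Q$. Every other entry $\phi$ of $U_3$ satisfies $\nab_3\phi=\PP$, and every other entry $\phi$ of $U_4$ satisfies $\nab_4\phi=\PP$. For example,
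\[
\nab_3\chi=\nu*(\la\Om\nab\eta,\,P)+\nu^2\,\la\eta*\la\eta+\chi*\chib.
\]
Finally,
\begin{equation}\label{K3}
\Lb(\la^2K)=\la\sdiv(\la\Bb)+(2\pr_u\log\la-\tr\chib)\la^2K.
\end{equation}
We define the energies
\[
\EE_3:=\|U_3\|_n^2+\|\la^2K\|_{n-1}^2,\qquad\qquad\EE_4:=\|U_4\|_n^2.
\]

\begin{lem}\label{YZ}
We have $\|(Y,Z)\|_n^2\le C_0(\EE_3+\EE_4)$.
\end{lem}
\begin{proof}
The entries of $Y$ and $P$ occur in $U_3$ or $U_4$. Since $\dk\tr\chi=\la\Theta+(\la\eta+\la\etab)\tr\chi$, it is controlled by \eqref{prod}. Next $\sdiv\widehat\chi=B+\frac12\nab\tr\chi$, so Lemma \ref{hodge} controls $\dk\chi$.

Let $\xi=\Om\eta=\nu\la\eta$. Up to polynomials in $Y$, we have $\la\sdiv\xi=P-\la\Om\mu$, $\la\curl\xi=Q$ and $\dk\xi=\la\Om\nab\eta$. Hence Lemma \ref{hodge} controls $\la\Om\nab\eta$. The conjugate quantities are treated in the same way.
\end{proof}

\subsection{The energy inequality}
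\begin{prop}\label{energy}
In $\kk$, we have $\pr_u\EE_3+\pr_v\EE_4\le C_0(\EE_3+\EE_4)$.
\end{prop}
\begin{proof}
Apply \eqref{du} to the entries of $U_3$ and to $\la^2K$, and \eqref{dv} to the entries of $U_4$. The terms $\PP$ are bounded by \eqref{prod} and Lemma \ref{YZ}. The right side of \eqref{K3} is needed only at order $n-1$, where its square norm is at most $C_0(\EE_3+\EE_4)$. There remain
\[
\big(\la B,\nu(\dk P-{}^*\dk Q)\big)_n+\big(P,\nu\la\sdiv(\la B)\big)_n+\big(Q,\nu\la\curl(\la B)\big)_n
\]
and its conjugate.

Consider first the terms in which a derivative falls on $\nu$. They contain two differentiated factors, each of order at most $n$, with total order at most $2m-1$. One of them has order at most $m-1$, so these terms are $O(\ep)(\EE_3+\EE_4)$.

In the other terms, we move $\dk^i$ inside by \eqref{ricci} and use
\[
\xi\cdot(\nab f-{}^*\nab f')+f\sdiv\xi+f'\curl\xi=\sdiv(f\xi)+\curl(f'\xi),
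\]
with $(\xi,f,f')=\dk^i(\la B,P,Q)$ and the new slots contracted by $h$. Integrating by parts leaves only terms with a factor $\dk\nu$ or $\dk h$. They are $O(\ep)(\EE_3+\EE_4)$.
\end{proof}

\subsection{End of the proof of Theorem \ref{M1}}
Along $L$ we have $|D(\la^{-2}\ga)|\le C_0\la^{-2}\ga$ as quadratic forms. By (D1), on every section,
\begin{equation}\label{bilip}
R^{-C_0}\ga_*\le\la^{-2}\ga\le R^{C_0}\ga_*,
\end{equation}
after identification along $L$. In particular, $\EE_3+\EE_4\les R^{C_0}$ on $\Si_3\cup\Si_4$.

Multiply the inequality of Proposition \ref{energy} by $e^{-C_0(u+v)}$ and integrate over the past of a point $(u,v)$. Since $\tau\le u+v\le\tau+1$, we obtain
\begin{equation}\label{flux}
\int_{-\iota u}^v\EE_3(u,v')\,dv'+\int_{-\iota v}^u\EE_4(u',v)\,du'\les R^{C_0}.
\end{equation}
By Proposition \ref{nulles}, $\nab_4X_4$ is a polynomial in $X_3$, $X_4$, $\la B$ and $\dk(\la\etab)$. Likewise, $\nab_3X_3$ is the sum of $\la\sdiv(\la\Bb)$, in the entry for $K$, and a polynomial in $X_3$, $X_4$, $\la\Bb$ and $\dk(\la\eta)$. Lemma \ref{product} gives
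\[
\pr_v\|X_4\|_{n-1}^2\le C_0\big(\|X_4\|_{n-1}^2+\EE_3\big),\qquad\pr_u\|X_3\|_{n-1}^2\le C_0\big(\|X_3\|_{n-1}^2+\EE_4\big).
\]
By Gr\"onwall's lemma and \eqref{flux}, $\|(X_3,X_4)\|_{n-1}\les R^{C_0}$.

By \eqref{bilip}, the scalar Sobolev inequalities $W^{1,2}\subset L^4$ and $W^{1,4}\subset L^\infty$ hold for $\la^{-2}\ga$ with constants $\les R^{C_0}$. They pass to tensors by Kato's inequality. Since $n-3=2m-5$, we obtain \eqref{high}, with an exponent independent of $m$.

It remains to prove smoothness up to the boundary of $\kk$. Here constants may depend on $\kk$ and on all derivatives of the data. Suppose that $\dk^{\le m'}(X_3,X_4)$ is bounded for some $m'\ge m$, and repeat the proof with $n=2m'-2$. Smallness was used to keep $C_0$ independent of $n$, which no longer matters, and for the absorption in Lemma \ref{hodge}, which can be done by Young's inequality. Thus the derivatives up to order $2m'-5>m'$ are bounded. By induction, all angular derivatives are bounded.

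Proposition \ref{nulles} and \eqref{ident} express $D$ of $\ga,\Om,\eta,\etab,\chib,\omb,K$ through angular derivatives. Applying $D^i$ to the $\nab_3$ equations of $\chi$ and $\om$ gives linear transport equations for $D^i(\chi,\om)$. Their coefficients and sources involve only angular derivatives of the basic quantities and of $D^j(\chi,\om)$ with $j<i$. By induction and conjugation, all derivatives of the Ricci coefficients are bounded.

In coordinates with $L=\pr_v$ and $\Lb=\pr_u+b$, we have $\pr_v\ga=2\chi$, $\pr_v\log\Om=\om$ and $\pr_vb=-[\Lb,L]$. Hence all derivatives of $\g$ are bounded, and $\g$ stays nondegenerate. \qed

\section{Transport estimates (proof of Theorem \ref{M2})}\label{sec6}
\subsection{The evolution lemma}
The next lemma needs no smallness. We will also use it on the initial cone.

\begin{lem}\label{evol}
On a piece $v\ge v_0$ of $C_u$, assume the first and third bounds in \eqref{hest}, and $|\dk^{\le j}\chi|\le M$. Suppose that one of the following holds:
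\begin{itemize}
\item[(a)] $\phi$ is a $1$--form with $D\phi+f\phi=F$, where $f\ge0$ and $|\dk^{\le j}f|\le M$. We put $d=1$.
\item[(b)] $\phi$ is a tensor with $\nab_4\phi+\frac d2\tr\chi\,\phi=F$, where $d\in\{1,2\}$.
\end{itemize}
Then, along each generator, with a constant depending on $A,\ka,j,M$ and the rank of $\phi$,
\[
|\dk^{\le j}(\la^d\phi)|(v)\les|\dk^{\le j}(\la^d\phi)|(v_0)+\int_{v_0}^ve^{-\frac\ka2(v-v')}|\dk^{\le j}(\la^dF)|(v')\,dv'.
\]
\end{lem}
\begin{proof}
In case (a), we count the slot of $\phi$ as new. By \eqref{sign}, the propagator from $v'$ to $v$ of the homogeneous equation for $\la\dk^i\phi$ has norm $\les e^{-\ka(v-v')}$.

In case (b), $\exp\int\tr\chi$ is the ratio of the area elements of $\ga$, which are comparable to those of $h$. By \eqref{hest},
\[
\frac{\la(v)^d}{\la(v')^d}\exp\Big(-\frac d2\int_{v'}^v\tr\chi\Big)\les e^{-d\ka(v-v')}.
\]
So the propagator for $\la^d\dk^i\phi$ obeys the same bound.

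By \eqref{comm}, the commuted equation of order $i$ has as sources $\dk^i(\la^dF)$ and bounded multiples of $\dk^{\le i-1}(\la^d\phi)$. Induction on $i$ gives the kernel $(1+v-v')^ie^{-\ka(v-v')}\les e^{-\frac\ka2(v-v')}$.
\end{proof}

\subsection{Interpolation}
\begin{lem}\label{interp}
In $\kk$, we have
\[
|\dk^{\le m+3}\chib|\les\ep^2e^{-\ka\tau}R^{\frac\ka2},\qquad|\dk^{\le m+3}(\la\eta)|\les R^{\frac\ka2},\qquad\ep^2e^{-\ka\tau}R^{\frac\ka2}\le\ep_0e^{-\frac\ka2\tau}.
\]
\end{lem}
\begin{proof}
Let $M_i:=\sup_{S_{u,v}}|\dk^i\phi|$. Landau's inequality along geodesics, in a parallel frame, gives $M_i^2\les M_{i-1}M_{i+1}$ on any closed surface, with a constant independent of the metric. Hence, for $m\le i\le m+3$,
\[
M_i\les M_m^{1-z}M_{2m-5}^z,\qquad z=\frac{i-m}{m-5}\le\frac{\ka}{2(C_*+2)}.
\]
We insert \eqref{boot} and \eqref{high}. For $\chib$ we also use $W\le Ae^{-\ka\tau}$ and $(\ep^2e^{-\ka\tau})^{-1}\le R^2$. This gives the first two bounds. The third holds since $\ep^2=\ep_0^{4/3}$ and $\ka/2\le\frac13$.
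\end{proof}

\subsection{Estimates for \texorpdfstring{$\chi$, $\om$, $\etab$ and $K$}{X3}}
The conjugates of \eqref{echib}, \eqref{eomb}, \eqref{eeta} and \eqref{eK} have the form
\begin{equation}\label{X3eq}
\begin{gathered}
\nab_3\chi,\ \Lb\om=\nu^2*\big(\dk(\la\eta),\ \la^2K,\ (\la\eta,\la\etab)*(\la\eta,\la\etab)\big)+\chi*\chib,\\
\la\nab_3\etab=\la\Bb+\chib*(\la\eta,\la\etab),\qquad\la^2\Lb K=\la^2\sdiv\Bb-\tr\chib\,\la^2K.
\end{gathered}
\end{equation}
We commute them with $\nab^i$ for $i\le m+1$. Every resulting term, including the commutators, contains a factor $\nu^2$ or a factor $\dk^{\le m+3}\chib$. At most one factor in a term is not controlled by \eqref{boot} and \eqref{nu}, and that factor is controlled by Lemma \ref{interp}. So every term is $O(\ep_0e^{-\ka\tau/2})$.

The weights $\la,\la^2$ are nonincreasing in $u$. Integrating from $\Si_3$ with \eqref{sign}, we obtain
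\begin{equation}\label{X3est}
|\dk^{\le m}\dk(\chi,\om)|+|\dk^{\le m+1}(\la\etab,\la^2K)|\les\ep_0,
\end{equation}
together with $|\chi|\le A+O(\ep_0)$ and $\ka-O(\ep_0)\le2\om\le q+O(\ep_0)$.

\subsection{Estimates for \texorpdfstring{$\nu$, $\eta$, $\chib$ and $\omb$}{X4}}\label{sX4}
Since $L\log\Om^2=2\om\le q+\ka$, the definition of $W$ and (D1) give $\nu^2\le\ep_0^2W$.

Lemma \ref{evol}(a), applied to \eqref{eeta} with $f=0$, and \eqref{X3est} give $|\dk^{\le m}(\la\eta)|\les\ep_0$.

Let $G$ be the right side of \eqref{echib}. Then $|\dk^{\le m}G|\les\ep_0^2W$, and \eqref{echib} splits into
\[
L\tr\chib+\tr\chi\tr\chib=\tr G,\qquad\qquad\nab_4\widehat{\chib}+\tfrac12\tr\chi\,\widehat{\chib}=\widehat G-\tfrac12\tr\chib\,\widehat\chi.
\]
By \eqref{weight}, both $\la^2W$ and $\la W$ are nondecreasing in $v$. We apply Lemma \ref{evol}(b), first with $d=2$ and then with $d=1$, and obtain
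\[
|\dk^{\le m}\chib|\les\ep_0^2W.
\]
Consequently the right side of \eqref{eomb} is $O(\ep_0^2W)$, along with $m$ derivatives $\dk$. Integrating gives $|\omb|\le A+O(\ep_0)$. Lemma \ref{evol}(a), applied to $\nab\omb$, gives $|\dk^{\le m-1}\dk\omb|\les\ep_0$. With \eqref{X3est}, this proves Theorem \ref{M2}. \qed

\section{Proofs of the existence and stability results}\label{sec7}
\subsection{Proof of Theorem \ref{thmA}}\label{pfA}
Fix any $\ka$ with $0<8\ka\le2p-1$, and take $q=1$. We put $v=\log s$ on $C_0$. We divide the affine parameter of $\Cb_0$ by a small constant $\delta$, and call the result $u$ in this proof. With a suitable normalization,
\[
\Om^2=\delta s,\quad2\om=1,\quad\etab=-\eta,\quad\chi=s\chi'\quad\text{on }C_0,\qquad\qquad\Om^2=\delta\quad\text{on }\Cb_0.
\]
Let $\la_0:=\ell s^{-3\ka}$. For any constant multiple $\la$ of $\la_0$,
\begin{equation}\label{WA}
W=\ell(1)^2\,\ell^{-2}s^{1+7\ka}\le\ell(1)^2c^{-2}s^{-\ka}.
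\end{equation}
So $\la$ is admissible for $A$ large. Below, $C$ may depend on the data, but not on $\delta$ or $\ep_0$.

\medskip\noindent\emph{Step 1. The metric $h$.} Let $\tilde\ga=\ell^{-2}\ga$, extended as a constant to $v\le0$. Define on $C_0$
\[
\tilde h(v):=2\ka\int_{-\infty}^ve^{-2\ka(v-v')}\tilde\ga(v')\,dv',\qquad h:=\ell^2\tilde h.
\]
By \eqref{growth}, $\tilde h\le c^{-1}\tilde\ga$. The logarithmic derivative of $\tilde\ga$ is bounded by $2A_0+2$, so $\tilde h\ge\ka(\ka+A_0+1)^{-1}\tilde\ga$. Also $D\tilde h=2\ka(\tilde\ga-\tilde h)\ge-2\ka\tilde h$, which is the last inequality of (D3).

We now fix $A$ in terms of $\ka,c,\ell(1),A_0$. This fixes $m$. Next,
\[
D\nab\tilde h+2\ka\nab\tilde h=\nab\chi*\tilde h,\qquad\nab\tilde h|_{v=0}=0.
\]
By \eqref{border}, the right side is bounded in the norm of $\tilde\ga$. By \eqref{growth}, the $\tilde\ga$--norm of a fixed covariant tensor increases at most by a bounded factor as $v$ grows. Hence $|\ell\nab h|\le C$.

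\medskip\noindent\emph{Step 2. The remaining quantities.} In this step $\la=\la_0$. By \eqref{border}, $|\dk^{\le2m+3}\chi|\le C$ on $C_0$. The area element is unbounded along each generator, so $\tr\chi>0$ by \eqref{ray}.

We apply Lemma \ref{evol}(b) to \eqref{eK}, and Lemma \ref{evol}(a) to \eqref{eeta}, which reads $D\eta+\tr\chi\,\eta=B$ on $C_0$. We get
\[
|\dk^{\le2m+1}(\la^2K,\la\eta,\la\etab)|\le C.
\]
We also have $\nu^2\le C\delta W$. At $v=0$, we have $\omb=0$, and $\chib$ is $\delta$ times a fixed tensor. The argument of Section \ref{sX4} therefore gives
\[
|\dk^{\le2m}\chib|\le C\delta W,\qquad|\dk^{\le2m}\omb|\le C\delta\qquad\text{on }C_0.
\]
On $\Cb_0\cap\{u\le1\}$, the same bounds hold for small $\delta$ because the data are smooth.

\medskip\noindent\emph{Step 3. Conclusion.} Take $\la=\ep_0^{3/2}\la_0$ and $\delta=\ep_0^6$. On $C_0\cup\Cb_0$ we then have $\mo_{2m}\le C\ep_0^{3/2}$, and $|\dk h|\le C\ep_0^{3/2}$ on $C_0$. On $\Cb_0$, the metric $\la^{-2}\ga$ is comparable to $\ep_0^{-3}\ga_*$. For $\ep_0$ small, (D1)--(D3) hold, and Theorem \ref{main} gives the solution with $u_*=\delta$.

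By \eqref{final} and \eqref{X3eq}, $|\Lb\om|+|\chib|\les W\les s^{-\ka}$. Hence $2\om=1+O(s^{-\ka})$, so $\Om^2$ is comparable to $\delta s$ and the affine parameter is comparable to $s$. The statement on $\ga$ follows from $\Db\ga=2\chib$. \qed

\subsection{Proof of Corollary \ref{corK}}
With $v=\log s$ and $\chi=s\chi'$, the Riccati equation on $C_0$ is
\begin{equation}\label{ricc}
\nab_4\chi=\chi-\chi^2-s^2\alpha,\qquad(\chi^2)_{AB}:=\chi_{AC}\chi^C_B.
\end{equation}
Choose $\frac12<p<p'<\min(p_0,1)$ such that $p'(1-p')>c_1$ and $\chi>p'\ga$ at $s=1$. At a first point where $\chi$ has the eigenvalue $p'$, we have $\nab_4\chi\ge p'-p'^2-c_1>0$ on the eigenvector, which is impossible. So $\chi>p'\ga$ on $C_0$. This gives \eqref{growth} with $\ell=s^p$. Moreover, $L\tr\chi\le\tr\chi-\frac12(\tr\chi)^2$, so $\chi$ is bounded.

We prove \eqref{border} by induction on $i$, with $\la=\ell$, $h=\ga$ and $\ka=p'-p$. In two dimensions,
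\begin{equation}\label{curlchi}
\nab_A\chi_{CE}-\nab_E\chi_{CA}=\ga_{AC}B_E-\ga_{EC}B_A.
\end{equation}
Applying $\sdiv-\nab\tr$ to \eqref{ricc}, and using \eqref{curlchi} and the variation of the Christoffel symbols, we find
\[
DB+(\tr\chi-1)B=-s^2\sdiv\alpha.
\]
Suppose that $\dk^{\le i-1}\chi$ is bounded. Since $\tr\chi>1$, Lemma \ref{evol}(a) bounds $\dk^{\le i-1}(\la B)$.

On old slots, $[\DD_4,\nab]$ involves $\nab\chi$ only through the left side of \eqref{curlchi}. Therefore $\Phi=\nab^i\chi$ satisfies
\[
\DD_4\Phi=\Phi-\chi\cdot\Phi-\Phi\cdot\chi+\nab^{i-1}B*\chi+\sum_{j=1}^{i-1}\nab^j\chi*\nab^{i-j}\chi-s^2\nab^i\alpha,
\]
where the dots act on the old slots. By \eqref{sign}, $L|\dk^i\chi|\le-(2p'-1)|\dk^i\chi|+C$. So $\dk^i\chi$ is bounded, and Theorem \ref{thmA} applies. \qed

\subsection{Proof of Theorem \ref{thmC}}
Let $x_1<x_0$ be small and $V_1:=2x_0/x_1$. On the background, put
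\[
v=\log\frac V{V_1},\qquad u=-\log\frac{-U}{x_1V_1},\qquad\text{so that}\quad\tau=u+v=\log\frac{x_1}x.
\]
Then $L=V\pr_V+xb$, $\Lb=-U\pr_U$ and $\Om^2=xV^2\Om_0^2$. From \eqref{selfsim} and \eqref{ident},
\[
\chi-\ga,\ \ \chib,\ \ 2\om-1,\ \ 2\omb+1=O(x),\qquad\qquad V\eta,\ \ V\etab,\ \ V^2K=O(1).
\]
The same bounds hold for all derivatives $V\nab$, with constants depending on $\g_0$. We choose
\[
A=2,\qquad q=\tfrac98,\qquad\ka=\tfrac1{20},\qquad\la=x_1^{\frac14}V_1e^{\frac78v-\frac18u},\qquad h=\ga,\qquad\ep_0=x_1^{\frac15}.
\]
Then $W=e^{(q+\ka-\frac74)\tau}\le e^{-\ka\tau}$, so $\la$ is admissible. On $\{\tau=0\}$ we have $\la=x_1^{1/4}V$. Hence $\mo_{2m}=O(x_1^{1/4})$ there, and $\la^{-2}\ga=x_1^{-1/2}\ga_0$. Also
\[
(D-\Db)\ga=2\chi-2\chib=(2+O(x_1))\ga,\qquad\text{while}\qquad\tfrac78+2\ka<1.
\]
Fix $x_1$ so small that $\ep_0\le\ep_*$ and that the inequalities in (D1)--(D3) hold strictly. By \eqref{cauchy}, they then hold for all data on $\{x=x_1,\ V\ge V_1\}$ which are close enough to those of $\g_0$, in a scale invariant norm of finite order.

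It remains to reach this hypersurface. We solve \eqref{EVE} from $(g,k)$ in the wave map gauge relative to $\g_0$, which is covariant under $(U,V)\mapsto(\varrho U,\varrho V)$. The past of $\{x=x_1,\ \varrho V_1\le V\le2\varrho V_1\}$, $\varrho\ge1$, is a fixed compact region after rescaling by $\varrho$, and it meets $\Si_0$ within $\{V\ge2\}$. We apply Cauchy stability to a slightly larger region. For $N$ large and $\ep_1$ small, the solution exists there and is as close to $\g_0$ as required, uniformly in $\varrho$. These solutions agree on overlaps by local uniqueness. Theorem \ref{main}, with $\iota=1$, now applies to $\Si:=\{x=x_1,\ V\ge V_1\}$. \qed

\section{Sharpness (proof of Theorem \ref{thmB})}\label{sec8}
Let $\mathring\ga$ be the unit round metric. Following \cite{Chr}, we write the metrics on $C_0$ as $\phi^2\bar\ga$, where $\bar\ga$ has the area form of $\mathring\ga$. The only constraint is
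\begin{equation}\label{rayphi}
\pr_s^2\phi=-\tfrac12|\widehat{\chi'}|^2\phi.
\end{equation}
We put $B':=\sdiv\chi'-\nab\tr\chi'$. This $1$--form is unchanged when $\ga$ is multiplied by a constant.

\subsection{A pulse joining two round cones}
\begin{lem}\label{pulse}
For any $d_0>0$, there is a family of solutions $\ga_\varsigma(y)=\phi^2\bar\ga$ of \eqref{rayphi}, with affine parameter $y\in[1,3]$ and smooth in $\varsigma\in[0,\frac12]$, such that:
\begin{itemize}
\item Near $y=1$, $\ga_\varsigma=y^2\mathring\ga$. Near $y=3$, $\bar\ga=\mathring\ga$, $\phi$ is constant on the sections, and $\pr_y\phi=\varsigma$.
\item $1\le\phi\le3$, $\ |\phi^2K-1|+|\bar\ga-\mathring\ga|_{C^2}+|d\phi|_{C^1}\le d_0$ on each section, and $\int_1^3|B'|_{C^1}\,dy\le d_0$.
\end{itemize}
\end{lem}
\begin{proof}
Take smooth functions $\rho_1,\rho_2$ on $\mathbb S^2$ with $\rho_1^2+\rho_2^2=1$, each compactly supported in a disc. On these discs, choose $\mathring\ga$--symmetric endomorphisms $T_1,T_2$ with eigenvalues $\pm1$, and put $T_3=T_1$. Take $f\in C_c^\infty(-1,1)$ with $\int f'^2=1$. For $0<\beta\ll d\ll1$ and $(y_1,y_2,y_3)=(2-d,2,2+d)$, set
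\[
\bar\ga=\mathring\ga\exp\Big(2\sqrt\beta\sum_{i=1}^3a_i(\theta)f\Big(\frac{y-y_i}\beta\Big)T_i\Big).
\]
The three bumps have disjoint supports in $y$. With $w_i=a_i^2$, equation \eqref{rayphi} becomes
\[
\pr_y^2\phi=-\sum_iw_i\,\beta^{-1}f'\Big(\frac{y-y_i}\beta\Big)^2\phi.
\]
Let $E_\beta(w_1,w_2,w_3)$ be the value of $(\phi,\pr_y\phi)$ at $y=3$, for the solution equal to $y$ near $y=1$. Using $(y-y_i)/\beta$ as the variable inside each bump, we see that $E_\beta$ is smooth down to $\beta=0$. At $\beta=0$, the function $\phi$ is piecewise linear, and its slope drops by $w_i\phi(y_i)$ at $y_i$.

By the implicit function theorem, there is a smooth $w^*(\varsigma,\beta)$, equal to $\frac{1-\varsigma}2$ at $\beta=0$, such that $E_\beta(0,w^*,0)$ has second component $\varsigma$. For $t\in[0,1]$, we put $w_2=(1-t)w^*$ and solve
\begin{equation}\label{match}
E_\beta(w_1,w_2,w_3)=E_\beta(0,w^*,0)
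\end{equation}
for $(w_1,w_3)$. At $\beta=0$, a solution is given by
\[
w_1\phi(y_1)=w_3\phi(y_3)=\frac{t(1-\varsigma)}{2-dw_2}.
\]
The derivatives of $E_0$ in $w_1$ and $w_3$ are the final values of two nonzero solutions of the same linear equation, vanishing at $y_1$ and $y_3$ respectively. They are independent, because the solution with value $0$ and slope $1$ at $y_1$ equals $d(2-dw_2)\ne0$ at $y_3$.

Hence \eqref{match} has a smooth solution for small $\beta$. It vanishes at $t=0$ by local uniqueness. So $w_i=t\,e_i(t,\varsigma,\beta)$ for $i=1,3$, with $e_i$ smooth and positive. We take $t=\rho_1^2$ and
\[
a_1=\rho_1\sqrt{e_1},\qquad a_2=\rho_2\sqrt{w^*},\qquad a_3=\rho_1\sqrt{e_3}.
\]
Then $\bar\ga$ is smooth, and the first assertion holds. Since $\phi$ is concave in $y$, with slope between $\varsigma$ and $1$, we have $1\le\phi\le3$.

If $\beta$ is small in terms of $d$, the $a_i$ are bounded in $C^3$ uniformly in $d$. Outside $|y-2|\le2d$, the metric is round. Inside, the angular derivatives of $\phi$ are $O(d)$ and those of $\pr_y\phi$ are $O(1)$. Also $\bar\ga-\mathring\ga=O(\sqrt\beta)$, and $\widehat{\chi'}=O(\beta^{-1/2})$ is supported in a set of length $O(\beta)$. All the quantities to be bounded by $d_0$ are therefore $O(d+\sqrt\beta)$.
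\end{proof}

\subsection{Construction of the data}
Fix a small universal $d_0$. We start with the two Minkowski cones from a unit sphere, so that $\ga=s^2\mathring\ga$ on $C_0$. Suppose that, after $j-1$ steps, $\ga=c_j^2(s-b_j)^2\mathring\ga$ for large $s$. For $R_j$ large and $\varsigma_j\in(0,\frac12]$, we replace $\ga$ by
\[
(c_jR_j)^2\,\ga_{\varsigma_j}(y),\qquad y=\frac{s-b_j}{R_j}\in[1,3].
\]
We continue $\phi$ linearly beyond $s_j:=b_j+3R_j$. Thus $c_{j+1}=\varsigma_jc_j$, and $s$ is comparable to $R_j$ on the $j$-th pulse.

In the limit we obtain a complete $C_0$ with $\tr\chi'>0$. Let $\ell(s):=\phi(s,\theta_0)$ for a fixed $\theta_0$. This function is concave, increasing, and equal to $s$ near $s=1$, so $0<s\ell'\le\ell$. The metric $\ga$ is uniformly comparable to $\ell^2\mathring\ga$, and the pulses are rescalings of a compact family. Hence $C_0$ has borderline decay at scale $\ell$.

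We choose
\[
\varsigma_j:=R_j^{-1-\frac1j},\qquad\text{with }R_j\text{ so large that }c_j^2\ge R_j^{-\frac1j}.
\]
From the $j$-th pulse to the next one, $\ell\gtrsim c_jR_j\max(1,\varsigma_js/R_j)$ with a universal constant. So
\[
\ell^2\gtrsim c_j^2R_j\varsigma_j\,s\gtrsim s^{1-\frac2j}.
\]
This proves the first assertion of Theorem \ref{thmB}.

\subsection{The trapped spheres}
Fix $j$ and the first $j-1$ pulses. We show that a trapped sphere forms when $R_j$ is large. The constants $C,c'>0$ below may depend on $j$ and on the earlier pulses, but not on $R_j$.

On $1\le s\le s_j$, conditions \eqref{growth} and \eqref{border} also hold with $s$ in place of $\ell$, with constants independent of $R_j$. We apply the proof of Theorem \ref{thmA} on this interval, with $p=1$ and $\ka=\frac1{9j}$, and keep its normalization. The solution exists for $0\le u\le1$, with $\delta$ independent of $R_j$, and $W=s^{-1+7\ka}$ by \eqref{WA}.

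\medskip\noindent\emph{The signs on $C_0$.} Equations \eqref{eeta} and \eqref{echib} give, on $C_0$,
\[
\pr_s(\phi^2\eta)=\phi^2B',\qquad\qquad\pr_s(\phi^2\tr\chib)=-2\delta\,\phi^2\big(K+\sdiv\eta-|\eta|^2\big).
\]
Between pulses $B'=0$, so $|\eta|_{C^1(\mathring\ga)}$ decays like $\phi^{-2}$. On the $j$-th pulse, Lemma \ref{pulse} bounds it by a universal multiple of $d_0$, provided $R_j$ is large. Hence
\begin{equation}\label{Kpos}
\phi^2\big(K-|\sdiv\eta|-|\eta|^2\big)\ge\tfrac12\qquad\text{for }s'_j\le s\le s_j,
\end{equation}
where $s_j'$ is independent of $R_j$. It follows that $\tr\chib<0$ at $s=s_j$ when $R_j$ is large. By the conjugate of \eqref{ray}, $\tr\chib$ stays negative on the whole incoming hypersurface $s=s_j$.

The trace of the conjugate of \eqref{echib} is
\begin{equation}\label{trchi3}
\Lb\tr\chi=-2\Om^2\big(K-\sdiv\eta-|\eta|^2\big)-\tr\chi\tr\chib.
\end{equation}
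At $u=0$ and $s=s_j$, we have $0<\tr\chi\le C\varsigma_j$, $|\tr\chib|\le C$, $\Om^2=\delta s_j$ and $\phi\le CR_j$. By \eqref{Kpos}, $\Lb\tr\chi\le-c'/R_j$ there, for $R_j$ large.

\medskip\noindent\emph{The second derivative.} We differentiate \eqref{trchi3} along $\Lb$. We use $\Lb\Om^2=2\omb\Om^2$, the identity $\Db\eta=2\nab\omb-\Db\etab$, and the conjugates of \eqref{eeta}, \eqref{ray} and \eqref{eK}. After inserting the weights, each term contains a factor $\nu^2$ or $\dk^{\le2}\chib$, and its other factors are bounded by \eqref{final}. Thus
\[
|\Lb^2\tr\chi|\le CW\le CR_j^{-1+7\ka}\qquad\text{for }s=s_j,\quad0\le u\le1.
\]
Recall that $\varsigma_j=R_j^{-1-9\ka}$. Taylor's formula along $\Lb$ gives, at $u=R_j^{-8\ka}$,
\[
\tr\chi\le CR_j^{-1-9\ka}-c'R_j^{-1-8\ka}+CR_j^{-1-9\ka}<0
\]
for $R_j$ large. This sphere is trapped. In the original affine parameter of $\Cb_0$, it lies at $u_j=\delta R_j^{-8\ka}$, which we can make smaller than $1/j$.

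Later pulses do not affect the region $s\le s_j$, so the $R_j$ can be chosen inductively. Finally, by the Raychaudhuri equation, any future extension of $C_{u_j}$ reaches a focal point within finite affine length. \qed

\begin{rk}\label{examples}
The same pulses give large data for Theorem \ref{thmA}. Fix $p\in(\frac12,1)$ and a large $T$, and take $R_j=T^j$ and $\varsigma_j=T^{p-1}$. Then $C_0$ has borderline decay at a scale $\ell$ comparable to $s^p$. At the end of every pulse, $s\tr\chi'=O(T^{p-1})$, whereas $s\tr\chi'=2$ on a Minkowski cone. So this cone comes close to being marginally trapped infinitely often, and still null infinity extends to its future.
\end{rk}

\end{document}
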